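\documentclass[12pt]{article}
\usepackage[margin=2cm]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Fil}{\operatorname{Fil}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\GK}{\dim_{\mathrm{GK}}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bs}{[\![}
\newcommand{\js}{]\!]}
\newcommand{\qb}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{thma}{Theorem}
\renewcommand{\thethma}{\Alph{thma}}
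\newtheorem{que}{Question}
\theoremstyle{definition}
\newtheorem*{rem}{Remark}
\newtheorem*{rems}{Remarks}

\title{Small supersingular representations of $\mathrm{GL}_n(\mathbb{Q}_p)$ and the kernel of generalized Montréal functors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every prime $p$ and every $n\geq 6$ we construct an absolutely irreducible admissible supersingular mod $p$ representation of $\GL_n(\Qp)$ that is killed by Breuil's generalization of Colmez' Montréal functor. Its Gelfand--Kirillov dimension is at most $9n-16$, whereas the flag variety has dimension $n(n-1)/2$. So two basic properties of complex supercuspidal representations of $\GL_n$, genericity and maximal growth, both fail in characteristic $p$. The proof rests on the growth rate of the span of a single vector under an abelian unipotent radical. We show that this rate is maximal whenever Breuil's functor is nonzero, and that it bounds the Gelfand--Kirillov dimension of any admissible representation from both sides. This also bounds the size of admissible unitary completions of locally algebraic representations. The examples come from hermitian theta series.
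\end{abstract}

\section{Introduction}

\subsection{Background and motivation}

The mod $p$ Langlands correspondence for $\GL_2(\Qp)$ is realized by Colmez' Montréal functor \cite{Colmez}. Among the irreducible admissible representations this functor kills only the characters. In particular it sees every supersingular representation. Schneider and Vignéras \cite{SV}, Breuil \cite{Breuil} and Zábrádi \cite{Zabradi} extended the construction to groups of higher rank. Breuil's functor $D^\vee_\xi$ is the one used in the local-global compatibility conjectures of Breuil, Herzig, Hu, Morra and Schraen \cite{BHHMS2}.

Both $D^\vee_\xi$ and Zábrádi's multivariable functor $D^\vee_\Delta$ are compatible with parabolic induction. By Herzig's classification \cite{Herzig} the essential problem is therefore their behaviour on the supersingular, or equivalently supercuspidal, representations. Jakovác and Zábrádi \cite[Theorems B and C]{JZ} proved that if $\pi$ is irreducible and $D^\vee_\Delta(\pi)\neq 0$, then $D^\vee_\Delta(\pi)$ is irreducible and determines $\pi$, and $D^\vee_\xi(\pi)$ is nonzero and finite dimensional. They single out the nonvanishing on supercuspidals as a main open problem. Marquis \cite{Marquis} showed that $D^\vee_\Delta$ fits badly with the conjectures of \cite{BHHMS2}, without deciding whether the cause is vanishing or lack of exactness. He also records that the nonvanishing is open for $D^\vee_\xi$.

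There are good reasons to hope that $D^\vee_\xi$ is nonzero on all supersingular representations. It is an analogue of the Whittaker functor, and every irreducible supercuspidal complex representation of $\GL_n(\Qp)$ has a Whittaker model by a theorem of Gelfand and Kazhdan \cite{GK}. Such a representation also has Gelfand--Kirillov dimension $n(n-1)/2$, the dimension of the flag variety \cite{Howe74}. In characteristic $p$ the dimension of the flag variety is again the answer for the representations of $\GL_2$ over a $p$-adic field that are studied in \cite{BHHMS1,Sorgdrager,Zhao}.

In this paper we show that in higher rank neither property survives in characteristic $p$.

\subsection{Main results and outline of the paper}

Our main result is the following (Theorem \ref{main}).

\begin{thma}\label{thmA}
Let $p$ be any prime and let $n\geq 6$. There exists an absolutely irreducible admissible supersingular representation $\pi$ of $\GL_n(\Qp)$ over a finite field of characteristic $p$ such that
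$$D^\vee_\xi(\pi)=0\qquad\text{and}\qquad \GK\pi\leq 9n-16\ .$$
\end{thma}

The bound is smaller than $n(n-1)/2$ as soon as $n\geq 18$. The vanishing does not depend on the finiteness conditions in Breuil's definition. Indeed, for $n\geq 7$ the operator from which the Frobenius of the $(\varphi,\Gamma)$-module is built is locally nilpotent, and this remains true for all the natural variants of that operator.

Both assertions are deduced from an estimate for one invariant. Put $a:=\lfloor n/2\rfloor$ and $b:=n-a$, and for $j\geq 0$ consider the compact abelian group
$$U_j:=\left\{\begin{pmatrix}1_a&u\\0&1_b\end{pmatrix}\ \middle|\ u\in p^{-j}M_{a\times b}(\Zp)\right\}\ .$$
The \emph{growth exponent} $\delta(\pi)$ is the infimum of those $d\geq 0$ such that for each $v\in\pi$ the span of $U_jv$ has dimension $O(p^{jd})$ as $j\to\infty$. The implied constant may depend on $v$. For smooth $\pi$ we always have $\delta(\pi)\leq ab=\lfloor n^2/4\rfloor$. The advantage of $\delta$ is that it cannot increase on passing to a quotient or on reducing a lattice modulo $p$. In contrast, the spaces of invariants that define $D^\vee_\xi$ and $\GK$ can grow under both operations. The next two theorems are purely local.

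\begin{thma}[Theorem \ref{criterion}]\label{thmB}
If $\pi$ is a smooth mod $p$ representation of $\GL_n(\Qp)$ with $D^\vee_\xi(\pi)\neq 0$, then $\delta(\pi)=\lfloor n^2/4\rfloor$.
\end{thma}

\begin{thma}[Theorem \ref{comparison}]\label{thmC}
If $\pi$ is a nonzero admissible smooth mod $p$ representation of $\GL_n(\Qp)$, then
$$\delta(\pi)\leq \GK\pi\leq 4\delta(\pi)+n\ .$$
\end{thma}

The content of Theorem \ref{thmC} is the upper bound. A large Gelfand--Kirillov dimension provides many vectors of each level, but we need one vector whose orbit is large at all scales. We first find a unipotent subgroup $V\cong\Qp^d$, with $d$ large, whose coordinates are algebraically independent on the characteristic variety of $\pi$. Then we use the self-injectivity of a localized truncated Rees ring to construct a linear map from $\pi^\vee$ to a finite quotient of the Iwasawa algebra of $\Zp^d$, whose precision exceeds its order of vanishing by $d+1$ (Lemma \ref{functional}). This fixed margin is enough. When the map is induced up to $p^{-j}\Zp^d$, it loses less than $d$ orders of precision however large $j$ is (Proposition \ref{entropy}).

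Since $\delta$ is defined in any characteristic, we obtain a consequence for Banach representations.

\begin{thma}[Corollary \ref{completions}]\label{thmD}
Let $\Sigma$ be a smooth representation of $\GL_n(\Qp)$ over a finite extension of $\Qp$ whose invariants under $1+p^mM_n(\Zp)$ have dimension $O(p^{md})$. Let $\Pi$ be an admissible unitary completion of the tensor product of $\Sigma$ with an algebraic representation. Then $\GK\Pi\leq 4d+n$. If $d<\lfloor n^2/4\rfloor$, then $D^\vee_\xi$ kills every subquotient of the reduction of $\Pi$.
\end{thma}

Theorems \ref{thmB}, \ref{thmC} and \ref{thmD} are proved in section \ref{sec:growth}. In section \ref{sec:theta} we construct a supersingular representation with $\delta\leq 2n-4$. We pair the theta series of hermitian lattices of rank $n$ with a cusp form of weight $n$ that is killed by the Hecke operator at $p$. This gives a function on a compact quotient $\Gamma\backslash\GL_n(\Qp)$, and we show that it can be made nonzero. It generates a representation of small growth, and its noncentral Hecke eigenvalues are divisible by $p$.

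Several ingredients have classical sources. Measuring a representation by its restriction to an abelian unipotent radical is the idea behind Howe's notion of rank \cite{Howe82}, developed for $\GL_n$ by Scaramuzzi \cite{Scaramuzzi}. The exponent $\delta$ replaces the rank in characteristic $p$, where there is no Fourier transform, by a dimension count in the style of algebraic entropy. Theta series were used by Howe and Piatetski-Shapiro \cite{HPS} to produce nongeneric cusp forms on $\mathrm{Sp}_4$. Admissible supersingular representations were obtained from automorphic forms by Herzig, Kozio\l{} and Vignéras \cite{HKV}, without control on their size.

\subsection{The special case of $\GL_6(\Qp)$}

Here is the proof of the vanishing in the first case to which it applies. For $n=6$ the group $U_j/U_0$ consists of $3\times 3$ matrices and has order $p^{9j}$. If $D^\vee_\xi(\pi)\neq 0$, then the $U_j$-translates of some finite set of vectors in $\pi$ span a space of dimension at least $p^{9j}$ for every $j$.

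Theta series provide equivariant maps from $C_c^\infty(\Qp^6\times\Qp^6,\CC)$ to automorphic forms. The only characters of $U_j$ that occur in the source correspond to singular $3\times 3$ matrices. These form a hypersurface, so the $U_j$-translates of any vector span a space of dimension $O(p^{8j})$. The same bound holds in every subquotient of the reduction of the image. Hence $D^\vee_\xi$ kills all these subquotients.

It remains to see that one of them is supersingular. Modulo $p$ and up to a unit, the five noncentral Hecke operators of $\GL_6(\Qp)$ all act on our theta series as the classical Hecke operator at $p$ in weight $6$. So it suffices to find a theta series that is not orthogonal to a form with complex multiplication by a field in which $p$ is inert.

\subsection{Notations and preliminaries}

\subsubsection{The group}
Let $n\geq 2$. Put $G:=\GL_n(\Qp)$, $K:=\GL_n(\Zp)$ and $K_m:=1+p^mM_n(\Zp)$ for $m\geq 1$. The matrix units are denoted by $e_{ij}$. Let $N$ be the group of upper triangular unipotent matrices, $N_0:=N\cap K$ and $H_{\Delta,0}:=[N,N]\cap K$. Let $N_1$ be the kernel of the homomorphism $N_0\to\Zp$ that adds up the entries just above the diagonal. We put $s:=\diag(p^{n-1},\dots,p,1)$, and $t_i:=\diag(p,\dots,p,1,\dots,1)$ with $i$ entries equal to $p$ for $1\leq i\leq n$. The integers $a,b$ and the groups $U_j$ are as above. Note that $N_0$ normalizes $U_j$ and that $U_j\leq s^{-j}N_0s^j$.

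\subsubsection{Coefficients and dimension}\label{sec:dim}
Throughout, $k$ is a finite field of characteristic $p$. For a smooth representation $\pi$ over $k$ we give $\pi^\vee:=\operatorname{Hom}_k(\pi,k)$ the contragredient action and the profinite topology. The group $K_2$ is uniform for every $p$. So the graded ring of $k\bs K_2\js$ with respect to its maximal ideal $\mathfrak m$ is the polynomial ring in the symbols $x_{ij}$ of the elements $[1+p^2e_{ij}]-1$, see \cite[Theorem 7.24]{DDMS}. In particular $k\bs K_2\js$ is noetherian. A smooth representation $\pi$ of $G$ is admissible if and only if $\pi^\vee$ is finitely generated over this ring, so admissibility passes to subquotients.

For admissible $\pi\neq 0$ we let $\GK\pi$ be the Krull dimension of $\gr_{\mathfrak m}\pi^\vee$. By \cite[Proposition 2.18]{EP} the dimension of $\pi^{K_m}$ lies between two positive constant multiples of $p^{m\GK\pi}$.

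We write $L$ for a finite extension of $\Qp$, with ring of integers $\mathcal O_L$ and uniformizer $\varpi$. If $\Pi$ is an admissible unitary Banach representation over $L$ with invariant unit ball $\Pi^0$, then $\GK\Pi:=\GK(\Pi^0/\varpi)$.

\subsubsection{The functor $D^\vee_\xi$}
If $H'$ is an open subgroup of a compact group $H$ and $v$ is fixed by $H'$, put $\Tr_{H/H'}v:=\sum_{h\in H/H'}hv$. Let $H$ be a closed subgroup with $H_{\Delta,0}\leq H\leq N_0$. Then $sHs^{-1}$ is an open subgroup of $H$, since $s$ acts on $N_0/H_{\Delta,0}\cong\Zp^{n-1}$ as multiplication by $p$. For a smooth representation $\pi$ of $G$ over $k$ we obtain an operator
$$F_H\colon\pi^H\to\pi^H\ ,\qquad F_Hv:=\Tr_{H/sHs^{-1}}(sv)\ ,$$
with $F_H^jv=\Tr_{H/s^jHs^{-j}}(s^jv)$. Write $F:=F_{N_1}$ and $k\bs N_0/N_1\js=k\bs X\js$. Then $\pi^{N_1}$ is a module over the skew polynomial ring $k\bs X\js[F]$, where $FX=X^pF$. Breuil's functor \cite{Breuil} is
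$$D^\vee_\xi(\pi):=\varprojlim_M M^\vee[X^{-1}]\ .$$
Here $M$ runs over the finitely generated $k\bs X\js[F]$-submodules of $\pi^{N_1}$ that have finite dimensional $N_0$-invariants and are stable under $\diag(z^{n-1},\dots,z,1)$ for all $z\in\Zp^\times$. The functor $D^\vee_\Delta$ is built in a similar way from $\pi^{H_{\Delta,0}}$. We shall not need its definition.

\subsubsection{Supersingular representations}\label{sec:ss}
For a $K$-fixed vector $v$ in any representation of $G$ put $T_iv:=\sum_{g\in Kt_iK/K}gv$. We use the following part of Herzig's classification \cite[Corollary 1.2, sections 4 and 9]{Herzig}. Suppose that an irreducible admissible representation of $G$ over $\overline{\mathbb F}_p$ contains a nonzero $K$-fixed vector killed by $T_1,\dots,T_{n-1}$. Then it is supersingular. Equivalently, it is not a subquotient of the parabolic induction of an irreducible admissible representation of a proper Levi subgroup. An absolutely irreducible representation over $k$ is called supersingular if it becomes so over $\overline{\mathbb F}_p$.

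\section{Growth along an abelian unipotent radical}\label{sec:growth}

\subsection{The growth exponent}

For a representation $\pi$ of $G$ over an arbitrary field $C$ we define
$$\delta(\pi):=\inf\left\{d\geq 0\ \middle|\ \dim_C C[U_j]v=O_v(p^{jd})\text{ for all }v\in\pi\right\}\in[0,\infty]\ .$$
We get the same number if we use finite dimensional subspaces in place of vectors.

\begin{lem}\label{permanence}
\begin{enumerate}[$(a)$]
\item If $\pi'$ is a subquotient of $\pi$, then $\delta(\pi')\leq\delta(\pi)$. If $\pi$ is the sum of subrepresentations $\pi_i$, then $\delta(\pi)=\sup_i\delta(\pi_i)$.
\item If $V$ is a finite dimensional representation of $G$, then $\delta(\pi\otimes V)\leq\delta(\pi)$.
\item If $\Sigma$ is a representation over $L$ and $\Sigma^0\subseteq\Sigma$ is any $G$-stable $\mathcal O_L$-submodule, then $\delta(\Sigma^0/\varpi)\leq\delta(\Sigma)$.
\item If $\pi$ is smooth and $\dim\pi^{K_m}=O(p^{md})$ with $d\geq 0$, then $\delta(\pi)\leq d$.
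\end{enumerate}
\end{lem}
\begin{proof}
Part $(a)$ is clear, and $(b)$ follows from $C[U_j](v\otimes w)\subseteq (C[U_j]v)\otimes V$. For $(c)$ note that a nontrivial $L$-linear relation among vectors of $\Sigma^0$ can be scaled to have integral coefficients, one of them a unit. So vectors with linearly independent reductions are linearly independent over $L$. For $(d)$ let $v\in\pi^{K_m}$. We have $U_j=t_a^{-j}U_0t_a^j$, and $t_a^jv$ is fixed by $K_{m+j}$. Since $U_0$ normalizes $K_{m+j}$, we obtain $t_a^j\,C[U_j]v\subseteq\pi^{K_{m+j}}$.
\end{proof}

\subsection{Generalized Montréal functors and maximal growth}

In this subsection $\pi$ is a smooth representation of $G$ over $k$. In characteristic $p$, a vector whose trace is nonzero has linearly independent translates. We need this for several vectors at once.

\begin{lem}\label{traces}
Let $H\leq G$ be a pro-$p$ subgroup, let $H_1,\dots,H_r\leq H$ be open subgroups and let $v_i\in\pi^{H_i}$. If the vectors $\Tr_{H/H_i}v_i$ are linearly independent, then $\sum_ik[H]v_i$ has dimension $\sum_i[H:H_i]$.
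\end{lem}
\begin{proof}
The $v_i$ define an $H$-equivariant map $\bigoplus_ik[H/H_i]\to\pi$. By assumption it is injective on $H$-invariants. So its kernel is a smooth representation of a pro-$p$ group without nonzero invariants, and therefore vanishes.
\end{proof}

\begin{lem}\label{descent}
Let $H_{\Delta,0}\leq H\leq N_0$ be a closed subgroup and let $W\subseteq\pi$ be a finite dimensional $H$-stable subspace with $\dim k[H]s^jW\geq[H:s^jHs^{-j}]$. Then for any subgroup $V\leq s^{-j}Hs^j$ normalized by $H$ we have $\dim k[V]W\geq[V:V\cap H]$.
\end{lem}
\begin{proof}
Put $H':=s^{-j}Hs^j$. The space $k[V]W$ is stable under the group $VH$, so $k[H']W$ is the sum of $[H':VH]$ translates of it. Hence
$$[H':VH]\,[V:V\cap H]=[H':H]\leq\dim k[H']W\leq[H':VH]\,\dim k[V]W\ .\qedhere$$
\end{proof}

\begin{thm}\label{criterion}
If $D^\vee_\xi(\pi)\neq 0$, then there is a finite dimensional subspace $W\subseteq\pi$ with $\dim k[U_j]W\geq p^{jab}$ for all $j\geq 0$. In particular $\delta(\pi)=\lfloor n^2/4\rfloor$.
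\end{thm}
\begin{proof}
One of the modules $M$ in the definition of $D^\vee_\xi(\pi)$ must be infinite dimensional. We start with the usual argument for the étale property \cite{Breuil}. Let $\varphi$ be the endomorphism $X\mapsto X^p$ of $k\bs X\js$ and consider
$$1\otimes F\colon\ \varphi^*M:=k\bs X\js\otimes_{\varphi,k\bs X\js}M\longrightarrow M\ .$$
The cokernel is generated over $k\bs X\js$ by finitely many torsion elements, so it is finite. As $M^{N_0}$ is finite, $M$ is the direct sum of a finite $k\bs X\js$-module and of $r$ copies of $k(\!(X)\!)/k\bs X\js$ for some $r$. The same holds for $\varphi^*M$ with the same $r$. Taking duals and comparing ranks, we see that the kernel of $1\otimes F$ has finite dimension, say $\kappa$.

Choose a finite $k\bs X\js$-submodule $W\subseteq M$ of dimension greater than $\kappa$. Put $W_j:=k\bs X\js F^jW$. Then $W_{j+1}$ is the image of the submodule $\varphi^*W_j\subseteq\varphi^*M$, which has dimension $p\dim W_j$. So
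$$\dim W_{j+1}-\kappa\geq p\dim W_j-2\kappa\geq p(\dim W_j-\kappa)\ ,$$
and $\dim W_j\geq p^j$ by induction.

Since $N_1$ is normal in $N_0$, the space $W_j$ is spanned by the vectors
$$uF^jw=\Tr_{N_1/us^jN_1s^{-j}u^{-1}}(us^jw)\qquad(u\in N_0,\ w\in W)\ .$$
We apply Lemma \ref{traces} to $p^j$ linearly independent vectors of this form and get
$$\dim k[N_0]s^jW\geq p^j\,[N_1:s^jN_1s^{-j}]=[N_0:s^jN_0s^{-j}]\ .$$
Now Lemma \ref{descent} with $H=N_0$ and $V=U_j$ gives $\dim k[U_j]W\geq[U_j:U_0]=p^{jab}$. Finally, $\delta(\pi)\leq ab$ because every vector is fixed by an open subgroup of $U_0$.
\end{proof}

With one more unit of room we can dispense with the submodules $M$ altogether.

\begin{pro}\label{nilpotent}
If $\delta(\pi)<\lfloor n^2/4\rfloor-1$, then $F_H$ is locally nilpotent on $\pi^H$ for every closed subgroup $H_{\Delta,0}\leq H\leq N_0$.
\end{pro}
\begin{proof}
Suppose that $v\in\pi^H$ satisfies $F_H^jv\neq 0$ for all $j$. By Lemma \ref{traces} we have $\dim k[H]s^jv=[H:s^jHs^{-j}]$. The group $V:=U_j\cap[N,N]$ is normalized by $N_0$ and contained in $s^{-j}H_{\Delta,0}s^j$. Moreover $V\cap H=U_0\cap[N,N]$ has index $p^{j(ab-1)}$ in $V$. So Lemma \ref{descent} with $W=kv$ gives $\delta(\pi)\geq ab-1$, a contradiction.
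\end{proof}

\subsection{Approximate functionals over commutative Iwasawa algebras}

Let $d\geq 1$, $V:=\Qp^d$ and $V_j:=p^{-j}\Zp^d$, written multiplicatively. We identify $R:=k\bs V_0\js$ with $k\bs x_1,\dots,x_d\js$ so that the $1+x_l$ form the standard basis of $V_0$. Let $\mathfrak n$ be the maximal ideal of $R$.

In this subsection $\pi$ is a smooth representation of $V$ over $k$ and $M:=\pi^\vee$. We assume given a filtration $M=\Fil^0\supseteq\Fil^1\supseteq\cdots$ with the following properties.
\begin{enumerate}[$(i)$]
\item Each $\Fil^r$ is an open $R$-submodule and $\mathfrak n\Fil^r\subseteq\Fil^{r+1}$.
\item The $k[x_1,\dots,x_d]$-module $\gr M$ is not a torsion module.
\end{enumerate}
We do not assume that $M$ is finitely generated over $R$, and we do not claim that there is a nonzero $R$-linear map $M\to R$. An approximation to such a map will do.

\begin{lem}\label{functional}
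There exist integers $c,h\geq 0$ and an $R$-linear map
$$\Phi\colon M/\Fil^c\longrightarrow R/\mathfrak n^{h+d+1}$$
whose image is not contained in $\mathfrak n^{h+1}/\mathfrak n^{h+d+1}$.
\end{lem}
\begin{proof}
By $(ii)$ there are $i\geq 0$ and $\mu\in\Fil^i$ such that the class $\overline\mu\in\gr^iM$ has zero annihilator in $k[x_1,\dots,x_d]$. Put $c:=i+d+1$. Set $\Fil^r:=M$ for $r<0$ and form
$$\widetilde M:=\bigoplus_{r\in\ZZ}\widetilde M_r\ ,\qquad \widetilde M_r:=\Fil^r/\Fil^{r+c}\ .$$
Let $y_l\colon\widetilde M_r\to\widetilde M_{r+1}$ be induced by multiplication by $x_l$, and let $t\colon\widetilde M_r\to\widetilde M_{r-1}$ be induced by the inclusion. These operators commute and $t^c=0$. So $\widetilde M$ is a module over
$$S:=k[y_1,\dots,y_d,t]/(t^c)\ ,$$
and $x_l\in R$ acts on each $\widetilde M_r$ as $ty_l$.

We claim that the class $\widetilde\mu\in\widetilde M_i$ of $\mu$ has zero annihilator in $S$. Otherwise, after multiplying by a power of $t$, we find a nonzero $g\in k[y]$ with $t^{c-1}g(y)\widetilde\mu=0$. The kernel of $t^{c-1}$ on $\widetilde M_r$ is $\Fil^{r+1}/\Fil^{r+c}$. So $g(x)\overline\mu=0$ in $\gr M$, contrary to the choice of $\mu$.

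The ring $S':=k(y_1,\dots,y_d)[t]/(t^c)$ is a localization of $S$ and is injective as a module over itself. By the claim, $\widetilde\mu$ generates a free $S'$-submodule of $S'\otimes_S\widetilde M$, which is then a direct summand. Hence there is an $S$-linear map $\Psi\colon\widetilde M\to S'$ with $\Psi(\widetilde\mu)=1$. Let $\Psi_0$ be its restriction to $\widetilde M_0=M/\Fil^c$. The class of $\mu$ in $\widetilde M_0$ is $t^i\widetilde\mu$, so $\Psi_0(\mu)=t^i$.

The space $\widetilde M_0$ is finite by $(i)$. So we can clear denominators and choose a nonzero $g\in k[y]$ with $g\Psi_0(\widetilde M_0)\subseteq S$. We may assume that $y_1^i$ divides $g$. Let $g_h\neq 0$ be a homogeneous component of $g$, of degree $h\geq i$. Grade $S$ by $\deg y_l=1$ and $\deg t=-1$. The component $S_{h-i}$ has a basis consisting of the monomials $y^\nu t^m$ with $0\leq m<c$ and $|\nu|=h-i+m$. The rule $y^\nu t^m\mapsto x^\nu$ identifies it with
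$$\mathfrak n^{h-i}/\mathfrak n^{h-i+c}\subseteq R/\mathfrak n^{h+d+1}\ ,$$
and turns multiplication by $ty_l$ into multiplication by $x_l$. Let $\Phi$ be the composite of $g\Psi_0$ with the projection to $S_{h-i}$. It commutes with the $x_l$, which act nilpotently on its source and target, so it is $R$-linear. Finally $\Phi(\mu)=g_h(x)\notin\mathfrak n^{h+1}$.
\end{proof}

So far we have used only the action of $V_0$. We now bring in the rest of $V$.

\begin{pro}\label{entropy}
There is a finite dimensional subspace $W\subseteq\pi$ with $\dim k[V_j]W\geq p^{jd}/d!$ for all $j\geq 0$.
\end{pro}
\begin{proof}
Take $c$, $h$ and $\Phi$ from Lemma \ref{functional}, and $\mu\in M$ with $\Phi(\mu)\notin\mathfrak n^{h+1}$. Since $\Fil^c$ is open, it is the orthogonal of a finite dimensional subspace $W\subseteq\pi$.

Fix $j$ and put $P:=p^j$. Then $R':=k\bs V_j\js=k\bs z_1,\dots,z_d\js$ with $z_l^P=x_l$. If $J\ni 1$ is a set of representatives of $V_j/V_0$, then $R'=\bigoplus_{u\in J}uR$. Define
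$$\Phi'\colon M\longrightarrow R'/\mathfrak n^{h+d+1}R'=\bigoplus_{u\in J}u\,(R/\mathfrak n^{h+d+1})\ ,\qquad \Phi'(\mu'):=\sum_{u\in J}u\,\Phi(u^{-1}\mu')\ .$$
As $\Phi$ is $R$-linear, each summand depends only on the coset $uV_0$. Hence $\Phi'$ is $V_j$-equivariant, and its image is an ideal of the finite ring $R'/\mathfrak n^{h+d+1}R'$. If $\mu'$ vanishes on $k[V_j]W$, then every $u^{-1}\mu'$ lies in $\Fil^c$ and $\Phi'(\mu')=0$. Therefore
$$\dim k[V_j]W\geq\dim\Phi'(M)\ .$$

Let $f\in R'$ be a lift of $\Phi'(\mu)$. Its component at $u=1$ shows that $f\notin\mathfrak n^{h+1}R'$. So $f$ contains a monomial $z^\nu$ with $\sum_l\lfloor\nu_l/P\rfloor\leq h$, and the order of $f$ as a power series in the $z_l$ is less than $P(h+d)$. On the other hand, all elements of $\mathfrak n^{h+d+1}R'$ have order at least $P(h+d+1)$. Thus $ff'\notin\mathfrak n^{h+d+1}R'$ for every nonzero polynomial $f'\in k[z_1,\dots,z_d]$ of degree less than $P$. We conclude that
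$$\dim\Phi'(M)\geq\binom{P+d-1}{d}\geq\frac{P^d}{d!}\ .\qedhere$$
\end{proof}

\subsection{Comparison with the Gelfand--Kirillov dimension}

\begin{thm}\label{comparison}
For every nonzero admissible smooth representation $\pi$ of $G$ over $k$ we have $\delta(\pi)\leq\GK\pi\leq 4\delta(\pi)+n$.
\end{thm}
\begin{proof}
The first inequality is Lemma \ref{permanence}$(d)$. For the second put $e:=\GK\pi$. We may assume $e>n$.

Let $\mathfrak p\subseteq k[x_{ij}]$ be a minimal prime in the support of $\gr_{\mathfrak m}\pi^\vee$ with $\dim k[x_{ij}]/\mathfrak p=e$. Choose a set $\mathcal B$ of $e$ pairs $(i,j)$ such that the corresponding $x_{ij}$ form a transcendence basis of the fraction field of $k[x_{ij}]/\mathfrak p$. At least $e-n$ of these pairs have $i\neq j$. For each such pair, the proportion of $a$-element subsets $I\subseteq\{1,\dots,n\}$ with $i\in I$ and $j\notin I$ equals $\frac{ab}{n(n-1)}\geq\frac14$. By averaging, there is such an $I$ for which
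$$\mathcal A:=\{(i,j)\in\mathcal B\mid i\in I,\ j\notin I\}$$
has $d\geq(e-n)/4$ elements. In particular $d\geq 1$.

The matrices $1+p^2\sum_{(i,j)\in\mathcal A}u_{ij}e_{ij}$ with $u_{ij}\in\Qp$ form a subgroup $V\cong\Qp^d$ of $G$. We have $V_0\leq K_2$, and the filtration $\Fil^r:=\mathfrak m^r\pi^\vee$ satisfies condition $(i)$ of the previous subsection. The prime $\mathfrak p$ is minimal in the support, so it is the annihilator of an element of $\gr_{\mathfrak m}\pi^\vee$. It meets $k[x_{ij}\mid(i,j)\in\mathcal A]$ only in $0$. So condition $(ii)$ holds, too.

Proposition \ref{entropy} gives a finite dimensional $W\subseteq\pi$ with $\dim k[V_j]W\geq p^{jd}/d!$ for all $j$. If $w$ is a permutation matrix carrying $\{1,\dots,a\}$ to $I$, then $V_j\leq wU_jw^{-1}$. Hence $\dim k[U_j]w^{-1}W\geq p^{jd}/d!$, and $\delta(\pi)\geq d\geq(e-n)/4$.
\end{proof}

\begin{cor}\label{completions}
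Let $\Pi\neq 0$ be an admissible unitary Banach representation of $G$ over $L$ and let $\Sigma\subseteq\Pi$ be a dense $G$-stable subspace with $\delta(\Sigma)\leq d$. Then $\GK\Pi\leq 4d+n$. If $d<\lfloor n^2/4\rfloor$, then $D^\vee_\xi$ vanishes on every subquotient of $\Pi^0/\varpi$.

The hypothesis $\delta(\Sigma)\leq d$ holds if $\Sigma$ is a quotient of $\Sigma'\otimes V$, where $V$ is finite dimensional and $\Sigma'$ is smooth with $\dim(\Sigma')^{K_m}=O(p^{md})$.
\end{cor}
\begin{proof}
By density we have $\Pi^0/\varpi=(\Sigma\cap\Pi^0)/\varpi$. So all its subquotients have growth exponent at most $d$ by Lemma \ref{permanence}$(a),(c)$, and Theorems \ref{comparison} and \ref{criterion} apply. The last sentence follows from Lemma \ref{permanence}$(a),(b),(d)$.
\end{proof}

\begin{rem}
In the same way, an admissible representation of $G$ that is a union of subrepresentations of Gelfand--Kirillov dimension at most $d$ has dimension at most $4d+n$. This uses the noncompactness of $G$ in an essential way. The representation $C^\infty(K,k)$ of $K$ has dimension $n^2$ and is a union of finite dimensional subrepresentations.
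\end{rem}

\section{Applications to supersingular representations}\label{sec:theta}

From now on $n\geq 6$. Let $\alpha\in\CC$ be a root of $X^2-X+p$ and put $E:=\mathbb Q(\alpha)$. This is an imaginary quadratic field with $\alpha\overline\alpha=p$. We write $D$ for its discriminant and $\epsilon$ for its quadratic character. The polynomial is congruent to $X(X-1)$ modulo $p$. So $p$ splits in $E$, and we may identify $E\otimes\Qp$ with $\Qp\times\Qp$ in such a way that $\alpha\in\Zp^\times\times p\Zp^\times$ and $\overline\alpha\in p\Zp^\times\times\Zp^\times$.

For $r\geq 1$ we equip $E^r$ with the positive definite form $Q(v):=\sum_iv_i\overline{v_i}$ and put
$$Y_r:=E^r\otimes\Qp=\Qp^r\times\Qp^r\ ,\qquad\Lambda_r:=\Zp^r\times\Zp^r\ .$$
On $Y_r$ we have $Q(x,y)={}^txy$. The group of $\Qp$-points of the unitary group of $Q$ is $\GL_r(\Qp)$, acting by $g(x,y)=(gx,{}^tg^{-1}y)$. For $r=n$ we simply write $Y$ and $\Lambda$.

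\subsection{Functions on a split hermitian space}

The group $G$ acts on $C_c^\infty(Y):=C_c^\infty(Y,\CC)$ by $(gh)(v)=h(g^{-1}v)$. The following is a quantitative form of the fact that this representation has rank at most $2$ in the sense of \cite{Howe82,Scaramuzzi}.

\begin{lem}\label{ranktwo}
We have $\delta(C_c^\infty(Y))\leq 2n-4$.
\end{lem}
\begin{proof}
Write $x=(x',x'')$ and $y=(y',y'')$ in $\Qp^a\times\Qp^b$. The element of $U_j$ with upper right block $u$ acts by
$$(uh)(x',x'',y',y'')=h(x'-ux'',\,x'',\,y',\,y''+{}^tu\,y')\ .$$
Let $\mathbf e$ be a character of $\Qp$ with kernel $\Zp$. Let $\widehat h(x^*,x'',y',y^*)$ be the Fourier transform of $h$ in the variables $x'$ and $y''$, taken with the kernel $\mathbf e({}^tx^*x'+{}^ty^*y'')$. Then
$$\widehat{uh}=\mathbf e(\operatorname{tr}(uZ))\,\widehat h\ ,\qquad Z:=x''\,{}^tx^*-y^*\,{}^ty'\in M_{b\times a}(\Qp)\ .$$
The matrix $Z$ has rank at most $2$. As $\widehat h$ has compact support, there is an $m\geq 0$ such that $p^mZ$ is integral on this support. For $u\in p^{-j}M_{a\times b}(\Zp)$ the multiplier depends only on $p^mZ$ modulo $p^{m+j}$. So all the $\widehat{uh}$ lie in the span of the restrictions of $\widehat h$ to the fibres of $p^mZ\bmod p^{m+j}$. Thus $\dim\CC[U_j]h$ is at most the number of classes modulo $p^{m+j}$ of matrices in $M_{b\times a}(\Zp)$ of rank at most $2$.

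The columns of such a matrix lie in a direct summand of $\Zp^b$ of rank $2$. So it is a product $Z_1Z_2$ with $Z_1\in M_{b\times 2}(\Zp)$ and $Z_2\in M_{2\times a}(\Zp)$, where two of the rows of $Z_1$ form the identity matrix. This leaves $2(b-2)+2a=2n-4$ free entries. The number of classes is therefore at most $\binom b2p^{(m+j)(2n-4)}$.
\end{proof}

Next we compute the Hecke operators on the characteristic function $\one_\Lambda$. This is an instance of Eichler's commutation relation. Let $\qb mi$ be the number of $i$-dimensional subspaces of $\Fp^m$. It is congruent to $1$ modulo $p$ whenever $0\leq i\leq m$. So for $1\leq i\leq n-1$ the integers
$$\beta_i:=\qb{n-1}{i}-\qb{n-2}{i-1}\qquad\text{and}\qquad\gamma_i:=\qb{n-1}{i-1}-\qb{n-2}{i-1}$$
are divisible by $p$.

\begin{lem}\label{eichler}
We have $T_n\one_\Lambda=\one_{\alpha^{-1}\overline\alpha\Lambda}$. For $1\leq i\leq n-1$ the identity
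$$T_i\one_\Lambda=\qb{n-2}{i-1}\left(\one_{\alpha^{-1}\Lambda}+p^{n-1}\one_{\overline\alpha\Lambda}\right)+\beta_i\one_\Lambda+\gamma_i\one_{\alpha^{-1}\overline\alpha\Lambda}$$
holds on the set $\{v\in Y\mid Q(v)\in\Zp\}$.
\end{lem}
\begin{proof}
The first statement holds because $t_n\Lambda=p\Zp^n\times p^{-1}\Zp^n$. The value of $T_i\one_\Lambda$ at $(x,y)$ is the number of lattices $p\Zp^n\subseteq\mathcal L\subseteq\Zp^n$ of index $p^i$ in $\Zp^n$ such that $x\in\mathcal L$ and $y$ lies in the dual of $\mathcal L$. So both sides vanish outside $\alpha^{-1}\Lambda=\Zp^n\times p^{-1}\Zp^n$.

Let $(x,y)\in\alpha^{-1}\Lambda$ with $Q(x,y)\in\Zp$. Let $\overline x\in\Fp^n$ be the reduction of $x$ and let $\ell$ be the linear form on $\Fp^n$ given by the reduction of $py$. Then $\ell(\overline x)=0$. We have to count the subspaces of codimension $i$ in $\Fp^n$ that contain $\overline x$ and lie in $\ker\ell$. Their number is
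$$\qb{n-2}{i-1}\ \text{ if }\overline x\neq0,\ \ell\neq0\ ;\qquad\qb{n-1}{i}\ \text{ if }\overline x\neq0,\ \ell=0\ ;$$
$$\qb{n-1}{i-1}\ \text{ if }\overline x=0,\ \ell\neq0\ ;\qquad\qb ni\ \text{ if }\overline x=0,\ \ell=0\ .$$
Inside $\alpha^{-1}\Lambda$ the condition $\ell=0$ defines $\Lambda$, the condition $\overline x=0$ defines $\alpha^{-1}\overline\alpha\Lambda$, and both together define $\overline\alpha\Lambda$. So the formula holds in the first three cases by the definition of $\beta_i$ and $\gamma_i$. In the last case its right hand side is
$$(p^{n-1}-1)\qb{n-2}{i-1}+\qb{n-1}{i}+\qb{n-1}{i-1}=p^i\qb{n-1}{i}+\qb{n-1}{i-1}=\qb ni\ ,$$
where we used $(p^{n-1}-1)\qb{n-2}{i-1}=(p^i-1)\qb{n-1}{i}$.
\end{proof}

\subsection{Theta series and a form with complex multiplication}

Put $\mathcal R:=\mathcal O_E[1/p]$. Let $c$ be a positive integer prime to $p$. We call $\phi\colon E^r\to\CC$ a \emph{tame function of period $c$} if it is supported on $c^{-1}\mathcal R^r$ and invariant under translation by $c\mathcal R^r$. As $c$ varies, these are exactly the restrictions of the Schwartz--Bruhat functions on $(E\otimes\mathbb A_f^p)^r$, where $\mathbb A_f^p$ is the ring of finite adèles away from $p$. For $g\in\GL_r(\Qp)$ and $\tau$ in the upper half plane put
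$$\theta_{\phi,g}(\tau):=\sum_{v\in E^r\cap g\Lambda_r}\phi(v)e^{2\pi iQ(v)\tau}\ ,\qquad\theta_\phi:=\theta_{\phi,1}\ .$$
This is a combination of theta series of cosets of the even lattice $c\mathcal R^r\cap g\Lambda_r$ in its dual. The lattice has rank $2r$ and level $c^2|D|$. We use two standard facts.
\begin{enumerate}[$(1)$]
\item The series $\theta_\phi$ is a holomorphic modular form of weight $r$ for a principal congruence subgroup of level prime to $p$. The map $\phi\mapsto\theta_\phi$ intertwines the Weil representation $\omega$ of $\SL_2(\mathbb A_f^p)$ with the usual action on such forms \cite{Weil}.
\item Call $\phi$ \emph{integral} if $Q$ takes values in $\ZZ[1/p]$ on its support. In this case $\theta_{\phi,g}$ lies in $M_r(\Gamma_1(c^2|D|))$ for all $g$. For $m$ prime to $cD$ the diamond operator acts by $\langle m\rangle\theta_{\phi,g}=\epsilon(m)^r\theta_{\phi(m\,\cdot),g}$. See \cite[section 4.9]{Miyake} or \cite[Chapter VI]{Ogg}.
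\end{enumerate}

We need to know that theta series detect a given cusp form. This is a nonvanishing statement of a familiar kind for theta lifts in the stable range. We give a direct proof by the Rankin--Selberg method, in order to keep the level prime to $p$. The first step is a weak form of the Siegel--Weil formula.

\begin{lem}\label{eisenstein}
Let $r\geq 3$ and let $\mathsf N$ be a positive multiple of $|D|$ prime to $p$. Let $\Gamma_\infty$ be the stabilizer of $\infty$ in $\SL_2(\ZZ)$ and write $(c_\gamma,d_\gamma)$ for the bottom row of $\gamma$. Then
$$\mathcal E_{r,\mathsf N}(\tau):=\sum_{\gamma\in\Gamma_\infty\backslash\Gamma_0(\mathsf N)}\epsilon(d_\gamma)^r(c_\gamma\tau+d_\gamma)^{-r}$$
equals $\theta_\phi$ for some tame function $\phi$ on $E^r$.
\end{lem}
\begin{proof}
Put $\mathcal G:=\SL_2(\mathbb A_f^p)$. The space of holomorphic forms of weight $r$ and level prime to $p$ is the direct sum of the $\mathcal G$-stable subspaces $\mathcal S$ of cusp forms and $\mathcal E$ of Eisenstein series. By $(1)$ the $\theta_\phi$ form a $\mathcal G$-stable subspace $\mathcal T\subseteq\mathcal S\oplus\mathcal E$. Attach to a form $f$ the function on $\mathcal G$ whose value at $g$ is the constant term of $gf$. This defines a $\mathcal G$-equivariant map with kernel $\mathcal S$.

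It sends $\theta_\phi$ to the function $g\mapsto(\omega(g)\phi)(0)$. This function lies in the representation $I$ obtained by unnormalized induction from the character $\epsilon^r|\cdot|^r$ of the Borel subgroup. In normalized terms the local components of $I$ are induced from characters of absolute value $|\cdot|^{r-1}$. Since $r-1>1$, they are irreducible and not unitarizable \cite[Chapter 2]{GGPS}. Hence the same holds for $I$. The map $\mathcal T\to I$ is nonzero, so it is onto.

Let $I'\cong I$ be the preimage of $I$ in $\mathcal E$. Then $\mathcal T\subseteq\mathcal S\oplus I'$, and $\mathcal T$ projects onto $I'$. The space $\mathcal S$ is a direct sum of irreducible unitary representations, none of which is isomorphic to $I'$. It follows that $I'\subseteq\mathcal T$.

For $\gamma\in\SL_2(\ZZ)$ the constant term of $\mathcal E_{r,\mathsf N}|\gamma$ is $\epsilon(d_\gamma)^r$ if $\gamma\in\Gamma_0(\mathsf N)$, and $0$ otherwise. By the Iwasawa decomposition some element of $I$ has the same values on $\SL_2(\ZZ)$. An Eisenstein series is determined by its constant terms at the cusps, so $\mathcal E_{r,\mathsf N}\in I'\subseteq\mathcal T$.
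\end{proof}

Choose an imaginary quadratic field $E'$ in which $p$ is inert. Choose an ideal $\mathfrak f$ of $E'$ prime to $p$ such that no root of unity other than $1$ is congruent to $1$ modulo $\mathfrak f$. Then there is a Hecke character $\Xi$ modulo $\mathfrak f$ with $\Xi((z))=z^{n-1}$ for $z\equiv1\pmod{\mathfrak f}$. By Hecke's theorem \cite[Theorem 4.8.2]{Miyake} the series
$$f(\tau):=\sum_{(\mathfrak a,\mathfrak f)=1}\Xi(\mathfrak a)e^{2\pi i\mathrm N(\mathfrak a)\tau}=\sum_{m\geq1}f_me^{2\pi im\tau}$$
is a cusp form of weight $n$. Its level is prime to $p$ and its nebentypus $\eta$ satisfies $\eta(-1)=(-1)^n$. It is an eigenform for the classical Hecke operator $T(p)$, with eigenvalue $f_p$. As $E'$ has no ideal of norm $p$, we have
\begin{equation}\label{cmform}
T(p)f=0\ ,\qquad f_1=1\ ,\qquad|f_m|\leq\sigma_0(m)m^{(n-1)/2}\ ,
\end{equation}
where $\sigma_0(m)$ is the number of divisors of $m$. We write $(\cdot,\cdot)$ for the Petersson product, linear in the first variable and normalized to be independent of the level.

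\begin{pro}\label{nonvanishing}
There exist an integral tame function $\phi$ on $E^n$ and roots of unity $\zeta,\zeta'$ such that
$$(\theta_\phi,f)\neq0\ ,\qquad\phi(\alpha v)=\zeta\phi(v)\ ,\qquad\phi(\overline\alpha v)=\zeta'\phi(v)\qquad(v\in E^n)\ .$$
\end{pro}
\begin{proof}
Let $c_0>1$ be the product of $|D|$ and the level of $f$. Then $\psi:=\eta\epsilon^n$ is an even Dirichlet character modulo $c_0$. For $l\geq1$ define a function $\phi_l$ on $E$ by $\phi_l(v):=\psi(m)$ if $v\in m+c_0^l\mathcal R$ with $m\in\ZZ$, and by $\phi_l(v):=0$ if there is no such $m$. It is an integral tame function of period $c_0^l$. Put $\mathsf N:=c_0^{2l}|D|$. By $(2)$ the form $\theta_{\phi_l}$ has weight $1$, level $\mathsf N$ and nebentypus $\epsilon\psi$.

The product $\theta_{\phi_l}\mathcal E_{n-1,\mathsf N}$ has weight $n$ and nebentypus $\eta$. By unfolding the Eisenstein series, its Petersson product with $f$ is a positive multiple of
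\begin{equation}\label{rankin}
\int_0^\infty\!\!\int_0^1\theta_{\phi_l}(x+iy)\overline{f(x+iy)}\,y^{n-2}\,dx\,dy=\frac{(n-2)!}{(4\pi)^{n-1}}\sum_{0\neq v\in\mathcal O_E}\phi_l(v)\,\overline{f_{|v|^2}}\,|v|^{2-2n}\ .
\end{equation}
By \eqref{cmform} the last sum is dominated, uniformly in $l$, by the convergent series $\sum_v\sigma_0(|v|^2)|v|^{1-n}$. For $v\in\ZZ$ we have $\phi_l(v)=\psi(v)$. For $v\in\mathcal O_E\setminus\ZZ$ we have $\phi_l(v)=0$ once $l$ is large. So as $l\to\infty$ the sum tends to
$$2\sum_{m\geq1}\psi(m)\overline{f_{m^2}}\,m^{2-2n}\ .$$
The term $m=1$ equals $1$. Since $\sigma_0(m^2)\leq2m$, the absolute values of the other terms add up to at most $\sum_{m\geq2}2m^{2-n}<1$. Hence \eqref{rankin} is nonzero for large $l$, and we fix such an $l$.

By Lemma \ref{eisenstein} we have $\mathcal E_{n-1,\mathsf N}=\theta_{\phi'}$ for a tame function $\phi'$ on $E^{n-1}$. So $\phi:=\phi_l\otimes\phi'$ satisfies $(\theta_\phi,f)\neq0$. Only integral exponents occur in the Fourier expansion of $\theta_\phi$. So $\theta_\phi$ does not change if we multiply $\phi$ by the characteristic function of $\{Q\in\ZZ[1/p]\}$. The result is still tame of the same period $c$, because $Q(v)$ modulo $\ZZ[1/p]$ depends only on the class of $v$ in $c^{-1}\mathcal R^n/c\mathcal R^n$. Thus we may take $\phi$ integral.

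Finally, $\alpha$ and $\overline\alpha$ are units of $\mathcal R$ of norm $p$. So they act on the space of integral tame functions of period $c$, by commuting operators of finite order. We write $\phi$ as a sum of simultaneous eigenvectors and keep one whose theta series is not orthogonal to $f$.
\end{proof}

\subsection{Reduction modulo $p$}

Fix $\phi$, $\zeta$ and $\zeta'$ as in Proposition \ref{nonvanishing}. Let $c$ be a period of $\phi$ that is divisible by the level of $f$. Let $\Gamma$ be the group of unitary matrices in $\GL_n(\mathcal R)$ that are congruent to $1$ modulo $c^2$. It preserves $\phi$. Since $Q$ is definite, $\Gamma$ is a discrete cocompact subgroup of $G$ \cite{Borel}. In particular each $\Gamma\backslash G/K_m$ is finite. So for any field $C$ the space $C^\infty(\Gamma\backslash G,C)$ is an admissible representation of $G$ under right translation.

\begin{pro}\label{eigenform}
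The function $\lambda(g):=(\theta_{\phi,g},f)$ is a nonzero $K$-fixed vector in $C^\infty(\Gamma\backslash G,\CC)$. It satisfies
$$T_i\lambda=(\beta_i+\gamma_i\zeta'\zeta^{-1})\lambda\quad(1\leq i\leq n-1)\qquad\text{and}\qquad T_n\lambda=\zeta'\zeta^{-1}\lambda\ .$$
The representation $\CC[G]\lambda$ has growth exponent at most $2n-4$.
\end{pro}
\begin{proof}
For an integer $m\geq0$ define
$$\Theta_m\colon C_c^\infty(Y)\to C^\infty(\Gamma\backslash G,\CC)\ ,\qquad\Theta_m(h)(g):=\sum_{v\in E^n,\ Q(v)=m}\phi(v)h(g^{-1}v)\ .$$
The nonzero terms come from vectors of given length in a lattice, so the sum is finite. The map $\Theta_m$ is $G$-equivariant, and $\Theta_m(h)$ depends only on the restriction of $h$ to $\{Q=m\}$. Put $A_m:=\Theta_m(\one_\Lambda)$. Then $A_m(g)$ is the $m$th Fourier coefficient of $\theta_{\phi,g}$.

All the $\theta_{\phi,g}$ lie in the finite dimensional space $M_n(\Gamma_1(c^2|D|))$. The Fourier coefficients span the dual of this space, so the functional $(\cdot,f)$ is a finite linear combination of them. Hence $\lambda$ is a finite linear combination of the $A_m$. It is therefore a $K$-fixed vector in $C^\infty(\Gamma\backslash G,\CC)$, and $\CC[G]\lambda$ is a subquotient of a finite direct sum of copies of $C_c^\infty(Y)$. The bound on the growth exponent follows from Lemmas \ref{ranktwo} and \ref{permanence}$(a)$. We have $\lambda(1)\neq0$ by the choice of $\phi$.

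Substituting $\alpha^{-1}v$, $\overline\alpha v$ and $\alpha^{-1}\overline\alpha v$ for $v$ in the sum, we find
$$\Theta_m(\one_{\alpha^{-1}\Lambda})=\zeta^{-1}A_{pm}\ ,\qquad\Theta_m(\one_{\overline\alpha\Lambda})=\zeta'A_{m/p}\ ,\qquad\Theta_m(\one_{\alpha^{-1}\overline\alpha\Lambda})=\zeta'\zeta^{-1}A_m\ ,$$
where $A_{m/p}:=0$ if $p\nmid m$. By Lemma \ref{eichler} this gives the formula for $T_n$, and for $i<n$ it gives
\begin{equation}\label{commutation}
T_iA_m=\zeta^{-1}\qb{n-2}{i-1}\left(A_{pm}+\zeta\zeta'p^{n-1}A_{m/p}\right)+(\beta_i+\gamma_i\zeta'\zeta^{-1})A_m\ .
\end{equation}
We have $\epsilon(p)=1$ and $\phi(pv)=\zeta\zeta'\phi(v)$. So $\langle p\rangle$ acts on $\theta_{\phi,g}$ by $\zeta\zeta'$, by $(2)$. Thus $A_{pm}(g)+\zeta\zeta'p^{n-1}A_{m/p}(g)$ is the $m$th Fourier coefficient of $T(p)\theta_{\phi,g}$, and \eqref{commutation} yields
$$(T_i\lambda)(g)=\zeta^{-1}\qb{n-2}{i-1}\,(T(p)\theta_{\phi,g},f)+(\beta_i+\gamma_i\zeta'\zeta^{-1})\lambda(g)\ .$$
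The level is prime to $p$, so the adjoint of $T(p)$ is $\langle p\rangle^{-1}T(p)$. This operator kills $f$ by \eqref{cmform}, and the first term vanishes.
\end{proof}

\begin{thm}\label{main}
Let $p$ be any prime and $n\geq6$. There exist a finite field $k$ of characteristic $p$ and an absolutely irreducible admissible supersingular representation $\pi$ of $\GL_n(\Qp)$ over $k$ with $\pi^K\neq0$ and $\delta(\pi)\leq2n-4$. It has the following properties.
\begin{enumerate}[$(a)$]
\item $D^\vee_\xi(\pi)=0$.
\item $\GK\pi\leq9n-16$.
\item If $n\geq7$, then $F_H$ is locally nilpotent on $\pi^H$ for every closed subgroup $H_{\Delta,0}\leq H\leq N_0$.
\end{enumerate}
\end{thm}
\begin{proof}
Fix a field isomorphism $\CC\cong\overline{\mathbb Q}_p$. The function $\lambda$ takes finitely many values. Let $L$ be a finite extension of $\Qp$ containing these values together with $\zeta$ and $\zeta'$, and let $k_0$ be its residue field. After scaling we may assume that $\lambda$ has values in $\mathcal O_L$ and that its reduction $\overline\lambda$ is nonzero. Put
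$$\Sigma:=L[G]\lambda\qquad\text{and}\qquad\Sigma^0:=\Sigma\cap C^\infty(\Gamma\backslash G,\mathcal O_L)\ .$$
Linear independence of $L$-valued functions is unaffected by extension of scalars. So $\delta(\Sigma)\leq2n-4$ by Proposition \ref{eigenform}, and $\delta(\Sigma^0/\varpi)\leq2n-4$ by Lemma \ref{permanence}$(c)$. Moreover $\Sigma^0/\varpi$ embeds in $C^\infty(\Gamma\backslash G,k_0)$, so it is admissible.

By Zorn's lemma the cyclic subrepresentation $k_0[G]\overline\lambda\subseteq\Sigma^0/\varpi$ has an irreducible quotient $\pi$. It is admissible by section \ref{sec:dim}, and $\delta(\pi)\leq2n-4$. The image of $\overline\lambda$ is a nonzero vector in $\pi^K$. Since $p$ divides $\beta_i$ and $\gamma_i$, Proposition \ref{eigenform} shows that this vector is killed by $T_1,\dots,T_{n-1}$.

The division ring $k:=\operatorname{End}_{k_0[G]}(\pi)$ acts faithfully on the finite nonzero space $\pi^K$. So it is a finite field. We regard $\pi$ as a representation over $k$, which does not change $\delta(\pi)$. By the density theorem $\pi$ is now absolutely irreducible. It is supersingular by section \ref{sec:ss}.

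Finally, we have
$$\lfloor n^2/4\rfloor-(2n-4)=(a-2)(b-2)\ .$$
This is at least $1$ for $n\geq6$ and at least $2$ for $n\geq7$. So $(a)$ follows from Theorem \ref{criterion} and $(c)$ from Proposition \ref{nilpotent}. Theorem \ref{comparison} gives $\GK\pi\leq4(2n-4)+n$, which is $(b)$.
\end{proof}

\begin{rems}
\begin{enumerate}
\item We also have $D^\vee_\Delta(\pi)=0$. Indeed, by \cite[Theorem B]{JZ} an irreducible representation with $D^\vee_\Delta\neq0$ has $D^\vee_\xi\neq0$.
\item Let $\Pi$ be the closure of $\Sigma$ in the space of continuous $L$-valued functions on $\Gamma\backslash G$. It is an admissible unitary Banach representation, and $\pi$ is a subquotient of its reduction. By Corollary \ref{completions} we have $\GK\Pi\leq9n-16$, and $D^\vee_\xi$ kills all subquotients of $\Pi^0/\varpi$.
\end{enumerate}
\end{rems}

\subsection{Open questions on the kernel of $D^\vee_\xi$}

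Our method says nothing for $n=3,4,5$, where $2n-4=\lfloor n^2/4\rfloor$. It also leaves open whether $D^\vee_\xi$ is finite dimensional on all irreducible admissible representations of $\GL_n(\Qp)$. The constant $9$ in Theorem \ref{main} is unlikely to be optimal. Theta lifts from $\GL_2$ to $\GL_n$ in characteristic $0$ are attached to the nilpotent orbit of type $(3,1^{n-3})$, whose dimension is $4n-6$. This suggests the following.

\begin{que}
Do the representations constructed above have Gelfand--Kirillov dimension at most $2n-3$?
\end{que}

Theorem \ref{thmA} does not contradict the conjectures of \cite{BHHMS2}, which concern generic local Galois representations. The local parameter that one expects for our examples is non-generic: it is the sum of a two-dimensional representation and of $n-2$ consecutive cyclotomic twists of one character. What the theorem shows is that the supersingular representations of $\GL_n(\Qp)$ are not all detected by Breuil's functor. Any general nonvanishing theorem must therefore have a further hypothesis, and the complex theory suggests a natural one.

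\begin{que}
Let $\pi$ be an irreducible admissible mod $p$ representation of $\GL_n(\Qp)$. Is $D^\vee_\xi(\pi)\neq0$ whenever $\GK\pi\geq n(n-1)/2$?
\end{que}

\end{document}
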